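\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\GL}{GL}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathbb Q}
\newcommand{\gen}[1]{\langle{#1}\rangle}

\title[Nonlinear equations with general coefficients]{Independent solutions of nonlinear differential equations with general coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that distinct solutions of the Burgers equation $y_t+yy_x=a$ with general right-hand side satisfy no differential relations beyond the equation itself. Its solution set is therefore strongly minimal but infinite-dimensional. Hence finite rank does not imply finite dimension in differentially closed fields with several derivations. The proof uses differential transcendence degree to count the parameters that a relation would cost. We also prove this independence for the general ordinary or partial differential equation of any positive order and any degree at least two. This answers Poizat's question, for nonconstant coefficients, in all degrees.
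\end{abstract}

\maketitle

\section{Introduction}

The roots of the general polynomial are as unrelated as roots can be: every permutation of them extends to an automorphism over the field of coefficients. One proves this by taking the roots, instead of the coefficients, as the independent variables. The same exchange shows that the general linear system $\delta(Y)=AY$ has differential Galois group $\GL_n$, so that linear superposition accounts for all relations among its solutions.

We study relations among the solutions of nonlinear equations, both ordinary and partial. Throughout, $F$ is a field of characteristic zero with $m\ge1$ commuting derivations $\delta,\partial_1,\dots,\partial_{m-1}$. When $m\ge2$ we write $\partial=\partial_1$. Solutions are taken in a large differentially closed field.

An infinite solution set is \emph{strongly minimal} if each of its definable subsets is finite or cofinite. Thus no further differential equation, whatever its coefficients, can cut out an infinite subset with infinite complement. Strongly minimal sets have rank one for the two usual ranks of model theory, those of Lascar and Morley.

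For $m=1$, a solution has finite rank exactly when it is \emph{finite-dimensional}, meaning that it generates a differential field of finite transcendence degree over the coefficients. For $m\ge2$, McGrail \cite{McGrail} announced a lower bound for Lascar rank in terms of the growth of transcendence degree. S\"uer \cite{Suer} disproved that bound using linear equations, whose rank is still infinite. This left the question of whether finite rank implies finite dimension, and in particular whether a strongly minimal set can be infinite-dimensional; see \cite{Suer} and \cite{Freitag} for background. To our knowledge the question has remained open.

Consider the inviscid Burgers equation
\begin{equation}\label{eq:burgers}
\delta y+y\,\partial y=a .
\end{equation}
We call $a$ \emph{general} if all of its derivatives are algebraically independent over $F$. Our main result is the following.

\begin{introthm}[Theorem \ref{thm:main}]\label{introthm:main}
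Let $m\ge2$ and let $a$ be general. If $y_1,\dots,y_k$ are distinct solutions of \eqref{eq:burgers}, then their derivatives not involving $\delta$, including the $y_i$ themselves, are algebraically independent over $F\gen a$. The solution set of \eqref{eq:burgers} is strongly minimal, and none of its points is finite-dimensional.
\end{introthm}

Variants of \eqref{eq:burgers} give strongly minimal sets of every differential type less than $m$, which is the largest possible range (Corollary \ref{cor:types}). For $m=2$ and $a=0$, the generic solution has Lascar rank one and infinite Morley rank (Corollary \ref{cor:hopf}). With one derivation these two ranks can also differ \cite{HS}, but they are then both finite or both infinite.

The \emph{general equation of order $h$ and degree $d$} is
\begin{equation}\label{eq:general}
\sum_\mu c_\mu\,\mu(y)=0 .
\end{equation}
Here $\mu$ runs over the monomials of degree at most $d$ in the derivatives of order at most $h$, and the $c_\mu$ are differential indeterminates over $F$. Poizat \cite{Poizat} asked whether general ordinary equations are strongly minimal. DeVilbiss and Freitag \cite{DF} proved this for $m=1$, $h\ge2$ and $d$ sufficiently large, and they conjectured that $d\ge2$ suffices. By \cite{FJM2}, their threshold for $d$ can be taken independent of $h$. We prove the conjecture for any number of derivations, with a stronger conclusion.

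\begin{introthm}[Corollary \ref{cor:general}]\label{introthm:general}
Let $m\ge1$, $h\ge1$ and $d\ge2$. If $y_1,\dots,y_k$ are distinct solutions of \eqref{eq:general}, then their derivatives involving $\delta$ fewer than $h$ times are algebraically independent over the differential field of coefficients. The solution set of \eqref{eq:general} is strongly minimal.
\end{introthm}

In fact only two of the coefficients need to be general (Theorem \ref{thm:two}). We also treat the general polynomial system, which is the nonlinear counterpart of $\delta(Y)=AY$ (Theorem \ref{thm:systems}).

Our strongly minimal examples all use a differentially transcendental coefficient. A natural next problem is to decide when \eqref{eq:burgers} is strongly minimal for a given rational function $a(t,x)$. Theorem \ref{thm:minimal} reduces this to showing that only finitely many solutions are exceptional. We also do not address Poizat's question with constant coefficients, for which see Jaoui \cite{Jaoui}.

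\bigskip

One step of the method comes from Tsui's work \cite{Tsui} on the general linear system. He measures the complexity of an object by the differential transcendence degree of a differential field to which it descends. He also uses the fact that the solutions of a general equation can replace its coefficients as indeterminates \cite[Example 2.2]{Tsui}. We apply this exchange in Lemma \ref{lem:exchange}. For the ideal of relations among several solutions, we too count parameters, with respect to all derivations but one. A relation that really involved the coefficients would cost one parameter at every further differentiation. So all relations descend to $F$ (Proposition \ref{prop:descent}). They are then excluded using characteristic directions, branch points or Lie brackets.

DeVilbiss and Freitag \cite{DF} also treat a general coefficient as a variable, and then linearize. The use of K\"ahler differentials for linearization goes back to Johnson \cite{Johnson}. The bracket argument in Theorem \ref{thm:systems} is modelled on the accessibility criterion of control theory \cite{SJ}. For ordinary equations, Freitag, Jaoui and Moosa \cite{FJM1} deduce the independence of all solutions from that of a few; see also \cite{FLLN}. Their argument needs finite rank as an input, and we do not use it.

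\section{Background}

Our references are \cite[Chapter II]{Kolchin} for differential algebra and \cite{McGrail} for model theory. Put $\Pi=\{\partial_1,\dots,\partial_{m-1}\}$ and $\Delta=\{\delta\}\cup\Pi$. Let $\Theta$ be the set of monomials in $\Pi$, including $1$. The \emph{order} of such a monomial is its degree.

We fix a saturated differentially closed $\Delta$-field $\U$. All other fields are small subfields of $\U$, and a bar denotes algebraic closure. Every small differential field embeds in $\U$, so the algebraic statements below hold for solutions in any differential field.

We write $F\{Y\}$ and $F\gen S$ for the differential polynomial ring and the differential field generated using $\Delta$. A subscript $\Pi$ indicates that only $\Pi$ is used.

\subsection{Differential transcendence degree}
Let $E$ be a $\Pi$-field. A family $(u_i)$ is \emph{$\Pi$-independent} over $E$ if the elements $\theta u_i$, for $\theta\in\Theta$, are algebraically independent over $E$. A single element is \emph{$\Pi$-transcendental} if it is $\Pi$-independent, and \emph{$\Pi$-algebraic} otherwise.

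By \cite[Chapter II, Sections 8--9]{Kolchin}, this notion of dependence is transitive and has the exchange property. It therefore defines a transcendence degree $\trdeg^\Pi$, which is additive in towers. In particular, a family that is $\Pi$-dependent over a $\Pi$-algebraic extension of $E$ is $\Pi$-dependent over $E$. The same definitions and facts apply to $\Delta$. When $m=1$, the set $\Pi$ is empty and $\Pi$-dependence is algebraic dependence.

For $f\in E\{Y_1,\dots,Y_k\}_\Pi$, let $f_{i,\theta}$ be the partial derivative of $f$ with respect to the variable $\theta Y_i$. Let $f^\delta$ be obtained by applying $\delta$ to the coefficients of $f$.

\begin{lemma}\label{lem:differentiate}
Let $u=(u_1,\dots,u_k)$ be $\Pi$-dependent over a $\Pi$-field $E$, and put $E'=E\gen{\delta E,u}_\Pi$. Then there is a relation
$$\sum_{i,\theta}c_{i,\theta}\,\theta(\delta u_i)=c$$
with $c,c_{i,\theta}\in E'$ and with the $c_{i,\theta}$ not all zero. In particular, $\delta u$ is $\Pi$-dependent over $E'$.
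\end{lemma}

\begin{proof}
Choose a nonzero $f\in E\{Y_1,\dots,Y_k\}_\Pi$ of least total degree with $f(u)=0$. Some $f_{i,\theta}$ is a nonzero polynomial. It has smaller degree, so $f_{i,\theta}(u)\ne0$. Applying $\delta$ to $f(u)=0$ gives $\sum f_{i,\theta}(u)\,\theta(\delta u_i)=-f^\delta(u)$.
\end{proof}

The next lemma supplies solutions to all of our equations.

\begin{lemma}\label{lem:existence}
Let $K$ be a $\Delta$-field. Let $R=K\gen s_\Pi$, where $s$ is a finite tuple of $\Pi$-indeterminates, and let $w$ be a tuple in $\overline R$ of the same length. Then $\delta$ extends from $K$ to a derivation of $\overline R$ that commutes with $\Pi$ and satisfies $\delta s=w$.
\end{lemma}

\begin{proof}
The derivations in $\Pi$ extend uniquely to $\overline R$. The elements $\theta s_i$ are algebraically independent over $K$, so the rule $\delta(\theta s_i)=\theta w_i$ defines a derivation $R\to\overline R$. It extends uniquely to $\overline R$. Each commutator $[\delta,\partial_j]$ is a derivation that vanishes on $K$ and on every $\theta s_i$. Hence it vanishes on $\overline R$.
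\end{proof}

\subsection{Rank and differential type}
We use the following facts from \cite{McGrail}. The theory of $\U$ is $\omega$-stable and eliminates quantifiers. The definable closure of a set is the differential field it generates. The field of constants is strongly minimal. A $\Delta$-transcendental element has Lascar rank $\omega^m$.

A complete type with infinitely many realizations is \emph{minimal} if every definable set contains either finitely many of them or all but finitely many. A minimal type has Lascar rank one.

Let $y$ be a finite tuple and $K$ a $\Delta$-field. Consider the transcendence degree over $K$ of the derivatives of $y$ of order at most $r$. For large $r$ it is a polynomial in $r$ of degree at most $m$ \cite[Chapter II, Section 12]{Kolchin}. The degree of this polynomial is the \emph{differential type} of $y$ over $K$. It is $0$ exactly when $y$ is finite-dimensional, and it is $m$ exactly when some coordinate of $y$ is $\Delta$-transcendental. So an element that is $\Delta$-algebraic and $\Pi$-transcendental has differential type $m-1$.

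\begin{defi}
A set $X\subseteq\U^n$ is \emph{symmetric over $K$} if the following holds for all $k$. Whenever $(y_1,\dots,y_k)$ and $(y_1',\dots,y_k')$ are tuples of distinct points of $X$, the assignment $y_i\mapsto y_i'$ extends to an isomorphism of $\Delta$-fields $K\gen{y_1,\dots,y_k}\to K\gen{y_1',\dots,y_k'}$ over $K$.
\end{defi}

\begin{lemma}\label{lem:symmetric}
Let $X$ be symmetric over $K$, and let $g$ be a differential polynomial over $\U$ with $r$ monomials. If $g$ vanishes at $r$ distinct points of $X$, then $g$ vanishes on $X$. Consequently, every definable set meets $X$ in a finite or a cofinite subset of $X$.
\end{lemma}

\begin{proof}
For $y\in X$, let $v(y)\in\U^r$ list the values at $y$ of the monomials of $g$. Let $V$ be the span of all the $v(y)$, and put $\rho=\dim V\le r$. Some $\rho$ points of $X$ give a basis of $V$. This is witnessed by a nonzero minor, so by symmetry any $\rho$ distinct points of $X$ give a basis of $V$. Since $g(y)$ is a linear function of $v(y)$, the first claim follows. The second follows by quantifier elimination.
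\end{proof}

Thus an infinite, definable, symmetric set is strongly minimal. Moreover, the only relations on it that are definable over $K$ are those built from equality.

\section{Descent of relations}

In this section $a=(a_1,\dots,a_N)$ is a tuple of differential indeterminates over $F$, and $K=F\gen a$. We begin with the exchange of a coefficient for a solution.

\begin{lemma}\label{lem:exchange}
If $a_1\in F\gen{y,a_2,\dots,a_N}$, then $y$ is $\Delta$-transcendental over $F$.
\end{lemma}

\begin{proof}
The field $F\gen{y,a_2,\dots,a_N}$ contains $K$, so it has $\Delta$-transcendence degree at least $N$ over $F$. It has $N$ generators, which must therefore be $\Delta$-independent.
\end{proof}

\begin{defi}
The \emph{ideal of relations} of a finite tuple $s$ over $K$ consists of the $\Pi$-polynomials over $K$ that vanish at $s$. It \emph{descends} to $F$ if it is generated by $\Pi$-polynomials with coefficients in $F$.
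\end{defi}

In the applications, $s$ will list the initial data of several solutions for an equation that can be solved for its highest $\delta$-derivative.

\begin{prop}\label{prop:descent}
Let $s$ be a finite tuple, and put $E=F\gen s_\Pi$. Suppose that every entry of $\delta s$ is $\Pi$-algebraic over $E\gen a_\Pi$. Then the derivatives $\theta\delta^ja_\alpha$, for $\theta\in\Theta$, $j\ge0$ and $1\le\alpha\le N$, are algebraically independent over $E$.

Consequently, the ideal of relations of $s$ over $K$ descends to $F$. In particular, if $s$ is $\Pi$-independent over $F$, then it is $\Pi$-independent over $K$.
\end{prop}

\begin{proof}
Put $E_0=E$ and $E_{j+1}=E_j\gen{\delta^ja}_\Pi$. We must show that $\delta^ja$ is $\Pi$-independent over $E_j$ for every $j$. Suppose that it is $\Pi$-dependent for some $j$.

By Lemma \ref{lem:differentiate}, the tuple $\delta^{j+1}a$ is $\Pi$-dependent over $E_j\gen{\delta E_j,\delta^ja}_\Pi$. This field lies in $E_{j+1}\gen{\delta s}_\Pi$, which is $\Pi$-algebraic over $E_{j+1}$ by hypothesis. Hence $\delta^{j+1}a$ is $\Pi$-dependent over $E_{j+1}$. By induction, $\trdeg^\Pi_{E_l}E_{l+1}\le N-1$ for all $l\ge j$. If $s$ has $|s|$ entries, we obtain
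$$\trdeg^\Pi_FE_l\le |s|+jN+(l-j)(N-1)\qquad(l\ge j).$$
On the other hand, $E_l$ contains the entries of $a,\delta a,\dots,\delta^{l-1}a$. These $lN$ elements are $\Pi$-independent over $F$. This is a contradiction once $l>|s|+j$.

The field $K$ is generated over $F$ by the derivatives of $a$, which we have just shown to be algebraically independent over $E$. So $K$ and $E$ are linearly disjoint over $F$. Expanding a relation over $K$ in an $F$-basis of $K$ therefore expresses it as a $K$-linear combination of relations over $F$.
\end{proof}

\section{Proof of the main theorem}

In this section $m\ge2$. A solution $y$ of \eqref{eq:burgers} determines the characteristic direction $\delta+y\partial$, and distinct solutions determine distinct directions. We first use this to reduce independence to a statement about one solution. This step works for any right-hand side.

\begin{prop}\label{prop:characteristics}
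Let $K$ be a $\Delta$-field and let $a\in K$. Let $y_1,\dots,y_k$ be distinct solutions of \eqref{eq:burgers}, each of which is $\Pi$-transcendental over $K$. Then $y_1,\dots,y_k$ are $\Pi$-independent over $K$.
\end{prop}

\begin{proof}
Put $L=K\gen{y_1,\dots,y_k}$, and let $\Omega=\Omega_{L/K}$ be the space of K\"ahler differentials. Elements of $L$ are algebraically independent over $K$ exactly when their differentials are linearly independent over $L$. Each $\eta\in\Delta$ acts on $\Omega$ by
$$\eta(f\,dg)=(\eta f)\,dg+f\,d(\eta g),$$
and these actions commute.

Let $M_j$ be the $L$-span of the elements $\theta\,dy_j=d(\theta y_j)$, for $\theta\in\Theta$. By hypothesis these elements form a basis of $M_j$. Define the \emph{order} of a nonzero element of $M_j$ to be the largest order of a monomial $\the$\-$\!\!$ occurring in it, where $\theta$ ranges over $\Theta$. We must show that the sum of the $M_j$ is direct.

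Since $da=0$, equation \eqref{eq:burgers} gives
$$\delta\,dy_j=-y_j\,\partial\,dy_j-(\partial y_j)\,dy_j .$$
Consider the operator $D=\delta+y_1\partial$ on $\Omega$. It satisfies $D(f\omega)=(Df)\omega+fD\omega$ for $f\in L$. If $\theta$ has order $r$, the Leibniz rule gives
$$D(\theta\,dy_j)=(y_1-y_j)\,\theta\partial\,dy_j+(\text{terms in $M_j$ of order at most $r$}).$$
So $D$ preserves every $M_j$, and it does not raise order on $M_1$. For $j\ne1$ we have $y_1-y_j\ne0$, so $D$ raises the order of each nonzero element of $M_j$ by exactly one.

By induction on the number of summands, we may assume that $M_2+\dots+M_k$ is direct. Suppose that $\omega$ is a nonzero element of $M_1\cap(M_2\oplus\dots\oplus M_k)$. As elements of $M_1$, the iterates $D^l\omega$ have bounded order, so they span a finite-dimensional space. But for some $j\ge2$, their components in $M_j$ have strictly increasing orders, so the iterates are linearly independent. This is a contradiction.
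\end{proof}

\begin{thm}\label{thm:minimal}
Let $K$ be a $\Delta$-field and let $a\in K$. The set $X^\circ$ of solutions of \eqref{eq:burgers} that are $\Pi$-transcendental over $K$ is infinite and symmetric over $K$. It is the set of realizations of a minimal type over $K$ of differential type $m-1$.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:existence} with $s=(s_1,\dots,s_k)$ and $w_i=a-s_i\partial s_i$. This shows that $X^\circ$ has at least $k$ points, for every $k$.

Let $y_1,\dots,y_k\in X^\circ$ be distinct. By \eqref{eq:burgers}, we have $K\gen{y_1,\dots,y_k}=K\gen{y_1,\dots,y_k}_\Pi$. By Proposition \ref{prop:characteristics}, this is the field of rational functions over $K$ in the $\theta y_i$. The action of $\delta$ on it is given by $\delta(\theta y_i)=\theta(a-y_i\partial y_i)$. Hence $X^\circ$ is symmetric.

By quantifier elimination, $X^\circ$ is the set of realizations of one complete type over $K$. This type is minimal by Lemma \ref{lem:symmetric}. Its realizations are $\Delta$-algebraic and $\Pi$-transcendental over $K$, so it has differential type $m-1$.
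\end{proof}

For a general right-hand side, descent shows that there are no other solutions.

\begin{thm}\label{thm:main}
Let $a$ be a differential indeterminate over $F$, and put $K=F\gen a$. Any distinct solutions $y_1,\dots,y_k$ of \eqref{eq:burgers} are $\Pi$-independent over $K$. The solution set is symmetric over $K$ and strongly minimal, and each of its points has differential type $m-1$ over $K$.
\end{thm}

\begin{proof}
Let $y$ be any solution. Since $a\in F\gen y$, Lemma \ref{lem:exchange} shows that $y$ is $\Delta$-transcendental over $F$. In particular it is $\Pi$-transcendental over $F$. We have $\delta y\in F\gen{y,a}_\Pi$, so Proposition \ref{prop:descent} applies with $s=(y)$. It shows that $y$ is $\Pi$-transcendental over $K$.

Thus $X^\circ$ is the whole solution set, and it is definable. The assertions now follow from Proposition \ref{prop:characteristics}, Theorem \ref{thm:minimal} and Lemma \ref{lem:symmetric}.
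\end{proof}

\begin{cor}\label{cor:types}
There is a strongly minimal set whose generic point has differential type $\tau$ if and only if $0\le\tau\le m-1$.
\end{cor}

\begin{proof}
A tuple of differential type $m$ has a $\Delta$-transcendental coordinate, so its Lascar rank is infinite. For $\tau=0$, take the field of constants.

Let $1\le\tau\le m-1$, and put $\Delta_0=\{\delta,\partial_1,\dots,\partial_\tau\}$. Choose $a$ to be $\Delta_0$-transcendental over $\Q$ and killed by the remaining derivations. Let $X$ be the set of solutions of \eqref{eq:burgers} killed by the remaining derivations.

The set $X$ is infinite: apply Lemma \ref{lem:existence} to $\Delta_0$, and let the other derivations act as zero. By Theorem \ref{thm:main} for $\Delta_0$, the set $X$ is symmetric over $\Q\gen a$ and its points have differential type $\tau$. It is strongly minimal by Lemma \ref{lem:symmetric}.
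\end{proof}

\begin{cor}\label{cor:hopf}
Let $m=2$. The generic type over $\Q$ of the equation $\delta y+y\partial y=0$ has Lascar rank one and infinite Morley rank.
\end{cor}

\begin{proof}
This type $p$ is the one in Theorem \ref{thm:minimal}, so it has Lascar rank one. Let $\varphi$ be a formula in $p$. By quantifier elimination, there is a nonzero $g\in\Q\{Y\}_\Pi$ such that every solution $y$ with $g(y)\ne0$ satisfies $\varphi$.

Choose $t,x\in\U$ with $\delta t=\partial x=1$ and $\partial t=\delta x=0$. Let $n\ge2$ be at least the order of $g$. Let $G$ be a polynomial of degree $n$ whose coefficients $c=(c_0,\dots,c_n)$ are constants algebraically independent over $\Q(t,x)$. Choose $y$ with $x=ty+G(y)$. Differentiating gives
$$(t+G'(y))\,\partial y=1,\qquad (t+G'(y))\,\delta y=-y .$$
So $y$ is a nonconstant solution of the equation.

The field of constants is algebraically closed, so $y$ is transcendental over it. Hence $c$ is the only tuple of constants with $x=ty+\sum c_jy^j$. Thus $c$ is definable from $(t,x,y)$, while $y$ is algebraic over $\Q(t,x,c)$.

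It follows that $y$ has Morley rank $n+1$ over $\Q(t,x)$. It also follows that $\Q(t,x)\gen y=\Q(t,x)\gen y_\Pi$ has transcendence degree $n+1$ over $\Q(t,x)$. The latter forces $y,\partial y,\dots,\partial^ny$ to be algebraically independent, so $g(y)\ne0$. Therefore $\varphi$ has Morley rank at least $n+1$ for all large $n$.
\end{proof}

\section{General equations of given order and degree}

We return to arbitrary $m\ge1$. Fix $h\ge1$ and $d\ge2$, and let
$$P=\sum_{e=0}^dp_e\cdot(\delta^hY)^e,\qquad p_e\in F\{Y,\delta Y,\dots,\delta^{h-1}Y\}_\Pi,\quad p_d\ne0 .$$
We impose no other condition on $P$.

\begin{thm}\label{thm:two}
Let $a,b$ be differential indeterminates over $F$, and put $K=F\gen{a,b}$. If $y_1,\dots,y_k$ are distinct solutions of
\begin{equation}\label{eq:two}
P(y)=a+by,
\end{equation}
then the elements $\delta^jy_i$, for $0\le j<h$ and $1\le i\le k$, are $\Pi$-independent over $K$. The solution set of \eqref{eq:two} is symmetric over $K$ and strongly minimal.
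\end{thm}

\begin{proof}
Put $u_j=(\delta^jy_1,\dots,\delta^jy_k)$ and $s=(u_0,\dots,u_{h-1})$. Let $E=F\gen s_\Pi$ and $z_i=\delta^hy_i$.

By Lemma \ref{lem:exchange}, each $y_i$ is $\Delta$-transcendental over $F$, so $p_d(y_i)\ne0$. Hence the polynomial $P_i(Z)=\sum_ep_e(y_i)Z^e\in E[Z]$ has degree $d$, and
$$P_i(z_i)-by_i=a .$$
In particular $z_i$ is algebraic over $E(a,b)$, so Proposition \ref{prop:descent} applies to $s$. It shows that all derivatives of $a$ and $b$ are algebraically independent over $E$. Thus $R=K\gen s_\Pi$ is purely transcendental over $E(a,b)$.

\smallskip
\emph{The $z_i$ can be conjugated separately.} Put $B=\overline{E(b)}$. The extension $B(z_i)/B(a)$ has degree $d$; let $N_i$ be its Galois closure. The finite branch points of $N_i$ on the $a$-line are the elements $P_i(\zeta)-by_i$, where $\zeta\in\overline E$ is a root of $P_i'$. The $y_i$ are distinct elements of $E$, and $b$ is transcendental over $\overline E$. So these sets of branch points are disjoint for different $i$.

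The intersection of $N_i$ with the compositum of the other $N_l$ is therefore unramified over the affine line. By the Riemann--Hurwitz formula it equals $B(a)$. Hence the Galois group of $N_1\cdots N_k$ over $B(a)$ is the product of the Galois groups of the $N_i$. This has two consequences.
\begin{enumerate}
\item The degree $[R(z_1,\dots,z_k):R]$ equals $d^k$.
\item For each $i$, some automorphism $\sigma$ of $\overline R$ over $R$ moves $z_i$ and fixes $z_l$ for all $l\ne i$. Here we use $d\ge2$.
\end{enumerate}
In both statements we pass from $E(a,b)$ to $R$ using that $R$ is purely transcendental over $E(a,b)$. Derivations extend uniquely to algebraic extensions, so $\sigma$ commutes with $\Pi$.

\smallskip
\emph{Independence.} By Proposition \ref{prop:descent}, it suffices to show that $s$ is $\Pi$-independent over $F$. Suppose that it is not. Then for some $j<h$, the tuple $u_j$ is $\Pi$-dependent over $F\gen{u_0,\dots,u_{j-1}}_\Pi$. Applying Lemma \ref{lem:differentiate} $h-j$ times gives a relation
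$$D_1z_1+\dots+D_kz_k\in E,$$
where the $D_i$ are $E$-linear combinations of elements of $\Theta$, not all zero.

Choose $i$ with $D_i\ne0$, take $\sigma$ as in (2), and put $w=\sigma z_i-z_i\ne0$. Applying $\sigma$ to the relation and subtracting gives $D_iw=0$. So $w$ is $\Pi$-algebraic over $E$.

We also have $P_i(z_i+w)=P_i(z_i)$. If $w$ were in $B$, this would give the identity $P_i(Z+w)=P_i(Z)$, because $z_i$ is transcendental over $B$. Such an identity is impossible in characteristic zero. So $w$ is transcendental over $E(b)$ and algebraic over $E(a,b)$. Therefore $a$ is algebraic over $E(b,w)$, and hence $\Pi$-algebraic over $E\gen b_\Pi$. This contradicts the $\Pi$-independence of $a$ and $b$ over $E$.

\smallskip
\emph{Symmetry.} We now know that $R$ is the field of rational functions over $K$ in the $\Pi$-derivatives of $s$. By (1),
$$R(z_1,\dots,z_k)\cong R[Z_1,\dots,Z_k]\big/\big(P_i(Z_i)-by_i-a : 1\le i\le k\big).$$
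The derivation $\delta$ sends $\theta\delta^jy_i$ to $\theta\delta^{j+1}y_i$, which is $\theta z_i$ when $j=h-1$. This determines all the derivations on $R$, and hence on its algebraic extension $R(z_1,\dots,z_k)$, which they preserve. So this field is $K\gen{y_1,\dots,y_k}$, and its description does not depend on the chosen solutions. The solution set is therefore symmetric over $K$.

Finally, apply Lemma \ref{lem:existence} to indeterminates $s_{ij}$, for $1\le i\le k$ and $0\le j<h$. Prescribe $\delta s_{ij}=s_{i,j+1}$ for $j<h-1$, and take $\delta s_{i,h-1}$ to be a root of the corresponding polynomial of degree $d$. This produces $k$ distinct solutions for every $k$. Lemma \ref{lem:symmetric} now gives strong minimality.
\end{proof}

\begin{cor}\label{cor:general}
Let $m\ge1$, $h\ge1$ and $d\ge2$, and let $K$ be the differential field generated over $F$ by the coefficients of \eqref{eq:general}. If $y_1,\dots,y_k$ are distinct solutions, then the elements $\delta^jy_i$ with $j<h$ are $\Pi$-independent over $K$. The solution set is symmetric over $K$ and strongly minimal.
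\end{cor}

\begin{proof}
Let $-a$ and $-b$ be the coefficients of the monomials $1$ and $Y$. Adjoin the other coefficients to $F$, and let $P$ be the sum of the other terms. Every derivative of order at most $h$ other than $\delta^hY$ involves $\delta$ fewer than $h$ times, and $P$ has degree $d$ in $\delta^hY$. So Theorem \ref{thm:two} applies.
\end{proof}

We end with ordinary systems. The \emph{general polynomial system} of degree $d$ in $n$ unknowns is
\begin{equation}\label{eq:system}
\delta y=\sum_\alpha a_\alpha v_\alpha(y).
\end{equation}
Here $v_\alpha$ runs over the monomial vector fields of degree at most $d$ on affine $n$-space, and the $a_\alpha$ are differential indeterminates over $F$. Linear systems ($d=1$) and the Riccati equation ($n=1$, $d=2$) have superposition laws. We show that in every other case the solutions are independent.

\begin{thm}\label{thm:systems}
Let $m=1$, $d\ge2$ and $(n,d)\ne(1,2)$. The $nk$ coordinates of any distinct solutions $y_1,\dots,y_k$ of \eqref{eq:system} are algebraically independent over $K=F\gen a$. The solution set is symmetric over $K$ and strongly minimal.
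\end{thm}

\begin{proof}
Put $s=(y_1,\dots,y_k)$, and let $\mathfrak p$ be its ideal of relations over $F$. By Proposition \ref{prop:descent}, it suffices to prove $\mathfrak p=0$ to obtain independence.

Let vector fields act diagonally on the $k$ copies of affine $n$-space. For $g\in\mathfrak p$ we have
$$0=\delta(g(s))=g^\delta(s)+\sum_\alpha a_\alpha\,(v_\alpha g)(s).$$
By Proposition \ref{prop:descent}, the $a_\alpha$ are algebraically independent over $F(s)$, so $v_\alpha g\in\mathfrak p$ for all $\alpha$. Thus $\mathfrak p$ is stable under the Lie algebra $\mathfrak l$ that the $v_\alpha$ generate over $\Q$.

Suppose first that $n\ge2$. Choose a nonzero linear form $\ell$ over $\Q$ that takes distinct values at the $y_i$. Let $e,u\in\Q^n$ satisfy $\ell(e)=0$ and $\ell(u)=1$, and view them as constant vector fields. Then $[\ell^2u,\ell^je]=j\,\ell^{j+1}e$, so $\ell^je\in\mathfrak l$ for all $j\ge0$. Write $e_ig$ for the derivative of $g$ along $e$ in the $i$th copy. For $g\in\mathfrak p$ we obtain
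$$\sum_{i=1}^k\ell(y_i)^j\,(e_ig)(s)=0\qquad(j\ge0).$$
The Vandermonde determinant gives $(e_ig)(s)=0$ for every $i$. The admissible forms $\ell$ are those outside finitely many proper subspaces, so we can choose two that are not proportional. Their kernels span $\Q^n$. Hence $\mathfrak p$ is stable under all partial derivatives.

If $n=1$, then $d\ge3$. Put $e=d/dY$. The identity $[Y^2e,Y^je]=(j-2)Y^{j+1}e$ shows that $Y^je\in\mathfrak l$ for all $j\ge0$. The Vandermonde determinant again shows that $\mathfrak p$ is stable under all partial derivatives.

In characteristic zero, a proper ideal that is stable under all partial derivatives is zero. This proves independence. The field $K\gen s=K(s)$ is thus a rational function field on which $\delta$ is determined by \eqref{eq:system}, so the solution set is symmetric. It is infinite by Lemma \ref{lem:existence}, and strongly minimal by Lemma \ref{lem:symmetric}.
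\end{proof}

\end{document}
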